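\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}
\def\be{\mathbf{e}}
\def\F{\mathcal{F}}
\def\V{\mathcal{V}}
\def\OO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\HH{\mathfrak{H}}

\title{Hermite limits and exact exponents for first-passage percolation under long-range dependence, with application to homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study first-passage percolation in $\R^d$, $d\ge2$, in a medium $\Phi(g)$, where $g$ is an isotropic Gaussian field whose covariance decays like $|x|^{-\beta}$, $0<\beta<1$. We attach to $\Phi$ an effective Hermite rank $m$. When $m\beta<1$, passage times at distance $L$ fluctuate on the scale $L^{1-m\beta/2}$ and converge to a Hermite process of order $m$. Geodesics wander by $L^{3/(3+m\beta)+o(1)}$, and the mean passage time exceeds its linear asymptote by $L^{(3-m\beta)/(3+m\beta)+o(1)}$. Every rank $m<1/\beta$ occurs. As a consequence, we solve the corrector problem for the eikonal equation in these media, in every dimension.
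\end{abstract}

\section{Main results of the paper}

\subsection{Minimal oscillatory integrals}

Let $d\ge2$. We are interested in the large-scale behaviour of the random distance
\begin{equation}\label{T}
T(x,y)=\inf_\gamma\int_\gamma\Phi(g),\qquad x,y\in\R^d,
\end{equation}
where
\begin{itemize}
\item $\gamma$ runs over the rectifiable paths from $x$ to $y$, and integrals along paths are taken with respect to arc length,
\item $g$ is a stationary isotropic Gaussian field with long-range dependence,
\item $\Phi:\R\to\R$ is bounded and Lipschitz, with $\inf\Phi>0$.
\end{itemize}
In dimension one there is nothing to minimize, and $\e T(0,x/\e)$ is the oscillatory integral $\int_0^x\Phi(g(y/\e))\,dy$. Its fluctuations are given by a Hermite process whose order is the Hermite rank of $\Phi$ \cite{DM,Taqqu}. Lechiheb, Nourdin, Zheng and Haouala \cite{LNZH} deduced from this the limit of the random corrector for one-dimensional elliptic equations. They point out that explicit formulas, on which this approach rests, are lost in higher dimension. For $d\ge2$, \eqref{T} is a model of first-passage percolation. The minimizing paths, called geodesics, adapt to the medium at every scale.

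The field $g$ is built from the following data.
\begin{itemize}
\item[1.] An exponent $\beta\in(0,1)$.
\item[2.] A smooth radial function $\varphi\ge0$ on $\R^d$, supported in the unit ball, with $\int\varphi^2=1$.
\item[3.] A measurable function $\sigma:(0,\infty)\to(0,\infty)$ such that
\begin{itemize}
\item[(3a)] $\int_0^\infty\sigma(r)^2\,dr/r=1$,
\item[(3b)] $\sigma(r)^2/\min(r^{\beta'},r^{-\beta})$ is bounded above and below for some $\beta'>0$,
\item[(3c)] $r^\beta\sigma(r)^2\to c_0$ as $r\to\infty$.
\end{itemize}
\item[4.] A white noise $W$ on $\R^d\times(0,\infty)$.
\end{itemize}
We set
\begin{equation}\label{g}
g(x)=\int q_x\,dW,\qquad q_x(y,r)=r^{-(d+1)/2}\sigma(r)\,\varphi\Big(\frac{x-y}r\Big).
\end{equation}

\begin{remark}
The field $g$ has unit variance, and its law is invariant under rigid motions. Its covariance is
\begin{equation}\label{R}
R(x)=\int_0^\infty(\varphi*\varphi)(x/r)\,\sigma(r)^2\,\frac{dr}r\ \sim\ c_1|x|^{-\beta}\qquad(|x|\to\infty),
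\end{equation}
with $c_1>0$. We work with its continuous version. Decompositions into scales such as \eqref{g} are customary in the percolation of strongly correlated fields, see \cite{Muirhead}.
\end{remark}

Let $\be$ be the first coordinate vector. By subadditivity, the time constant $\mu=\lim_{L\to\infty}\E\,T(0,L\be)/L$ exists. Write $T^{g+t}$ for the distance \eqref{T} with $g+t$ in place of $g$, and put
\begin{equation}\label{V}
V_k(L)=\frac1L\,\frac{d^k}{dt^k}\Big|_{t=0}\E\,T^{g+t}(0,L\be).
\end{equation}
The derivatives exist, see Section \ref{sCM}. In dimension one, $V_k(L)$ would be the Hermite coefficient $\E[\Phi(g(0))H_k(g(0))]$, where $H_k$ is the $k$th monic Hermite polynomial. For $d\ge2$ it depends on $L$, and its convergence is part of the problem.

Our first result says that $T$ behaves like an integral along the straight segment $[x,y]$, with renormalized coefficients.

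\begin{theorem}\label{red}
Let $m\ge1$, and assume that $V_k(L)\to0$ for $1\le k<m$ (there is no assumption if $m=1$). Set
\[
\alpha=\frac{\min(m\beta,1)}2,\qquad \xi=\frac3{3+2\alpha},\qquad \zeta=2\xi-1 .
\]
Then $V_k=\lim_{L\to\infty}V_k(L)$ exists whenever $k\beta<2(1-\zeta)$. Moreover, for all $p<\infty$, $\eta>0$ and $|x-y|\ge1$,
\begin{equation}\label{reduction}
\bigg\|T(x,y)-\mu|x-y|-\sum_{m\le k<2(1-\zeta)/\beta}\frac{V_k}{k!}\int_{[x,y]}H_k(g)\bigg\|_{L^p(\Omega)}\le C_{p,\eta}\,|x-y|^{\zeta+\eta}.
\end{equation}
\end{theorem}

If $m\beta<1$, then $m\beta<2(1-\zeta)$, so that $V_m$ exists. Applying the theorem with $m=1,2,\dots$ in turn gives two possibilities. Either there is a first integer $1\le m<1/\beta$ with $V_m\ne0$, which we call the \emph{effective Hermite rank} of $\Phi$, or else $T(0,L\be)-\mu L$ is of order at most $L^{1/2+o(1)}$.

To describe the limit in the first case, let $q^\infty_x$ be the kernel in \eqref{g} with $\sigma(r)^2$ replaced by $c_0r^{-\beta}$. Denoting by $I_m$ the multiple Wiener--It\^o integral with respect to $W$, we put
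\begin{equation}\label{Z}
Z(x,y)=I_m\Big(\int_{[x,y]}(q_z^\infty)^{\otimes m}\,dz\Big).
\end{equation}

\begin{theorem}\label{main}
Assume that $\Phi$ has effective Hermite rank $m<1/\beta$, and set
\[
H=1-\frac{m\beta}2,\qquad \xi=\frac3{3+m\beta},\qquad \zeta=\frac{3-m\beta}{3+m\beta}.
\]
\begin{itemize}
\item[(i)] As $L\to\infty$,
\[
\Big\{\frac{T(Lx,Ly)-\mu L|x-y|}{L^H}\Big\}_{x,y\in\R^d}\Longrightarrow\Big\{\frac{V_m}{m!}\,Z(x,y)\Big\}_{x,y\in\R^d}
\]
in law, for the topology of locally uniform convergence. The process $t\mapsto Z(0,t\be)$ is a multiple of the Hermite process of order $m$ and index $H$. For fixed $x,y$ all moments converge, and
\[
\operatorname{Var}T(0,L\be)\sim\frac{V_m^2\,c_1^m}{m!\,H(2H-1)}\,L^{2H}.
\]
\item[(ii)] For all $\eta,K>0$, with probability at least $1-C_{\eta,K}L^{-K}$, every geodesic $\gamma$ from $0$ to $L\be$ satisfies
\[
L^{\xi-\eta}\le\max_{z\in\gamma}\operatorname{dist}\big(z,[0,L\be]\big)\le L^{\xi+\eta}.
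\]
\item[(iii)] $\E\,T(0,L\be)-\mu L=L^{\zeta+o(1)}$ as $L\to\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
None of the three exponents depends on $d$. By (iii), the exponent $\zeta$ in \eqref{reduction} is then optimal. Since $H>\zeta=2\xi-1$, the KPZ relation fails for the standard deviation of $T$, while it holds for the non-random fluctuation in (iii). The value of $\xi$ balances the length $w^2/L$ of a detour of width $w$ against the variation $L^{1/2}w^{(1-m\beta)/2}$ of the line integral of $H_m(g)$.
\end{remark}

\subsection{Application to homogenization}

Let $U\subset\R^d$ be open and bounded, and let $b:\partial U\to\R$ be Lipschitz with constant at most $\inf\Phi$. Consider the eikonal equation
\begin{equation}\label{eik}
\begin{cases}|\nabla u^\e(x)|=\Phi\big(g(x/\e)\big),&x\in U,\\ u^\e=b&\text{on }\partial U,\end{cases}
\end{equation}
and its homogenized version $|\nabla\bar u|=\mu$, with the same boundary values. Their unique viscosity solutions are (see \cite{Ishii,Lions})
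\[
u^\e(x)=\min_{y\in\partial U}\big\{b(y)+\e T(y/\e,x/\e)\big\},\qquad
\bar u(x)=\min_{y\in\partial U}\big\{b(y)+\mu|x-y|\big\}.
\]
Let $\Gamma(x)$ be the set of minimizers in the second formula.

\begin{theorem}\label{corr}
Assume that $\Phi$ has effective Hermite rank $m<1/\beta$. Then, as $\e\to0$,
\[
\Big\{\frac{u^\e(x)-\bar u(x)}{\e^{m\beta/2}}\Big\}_{x\in\overline U}\Longrightarrow\Big\{\min_{y\in\Gamma(x)}\frac{V_m}{m!}\,Z(y,x)\Big\}_{x\in\overline U}
\]
in the sense of finite-dimensional distributions. The convergence also holds in law in $C(A)$, for every compact set $A\subset\overline U$ on which $\Gamma$ is single-valued.
\end{theorem}

The effective rank cannot be read off from the Hermite expansion of $\Phi$, so one has to show that the hypothesis of Theorems \ref{main} and \ref{corr} can be met.

\begin{theorem}\label{ranks}
\begin{itemize}
\item[(i)] If $\Phi$ is of class $C^1$ with $\Phi'>0$, its effective Hermite rank is $1$.
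\item[(ii)] Every integer $1\le m<1/\beta$ is the effective Hermite rank of some smooth $\Phi$. If $\beta<1/2$, then $1+\delta\cos$ has effective Hermite rank $2$ for all small $\delta>0$.
\end{itemize}
\end{theorem}

Thus the increasing profiles in (i) lead to fractional Brownian motion, whatever their contrast, and $1+\delta\cos$ leads to the Rosenblatt process.

Theorem \ref{corr} is a counterpart, for a nonlinear equation in any dimension, of the one-dimensional results of \cite{BGMP,GB,LNZH}. For linear elliptic equations in dimension $d\ge2$, Duerinckx, Fischer and Gloria \cite{DFG} obtained fractional Gaussian limits, by means of correctors and elliptic regularity. For Hamilton--Jacobi equations, error estimates under finite range of dependence are proved in \cite{ACS}. A central limit theorem for a class of examples, notably in dimension one, is proved in \cite{Rez}.

In first-passage percolation with short-range dependence, the classical upper bounds are $1/2$ for the fluctuation exponent \cite{Kesten,Alexander} and, when the limit shape is curved, $3/4$ for the wandering exponent \cite{NewmanPiza,HN}. Our exponents tend to these values as $m\beta\uparrow1$. For Riemannian and rotationally invariant models, including recent progress on fluctuation bounds, see \cite{LW,BSS1,BSS2,AB}. For the KPZ relation see \cite{Chatterjee}, and for a central limit theorem in thin cylinders see \cite{CD}.

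Shortest paths in isotropically correlated potentials were studied numerically, and by a Flory argument, in \cite{SR}. The closest rigorous work is that of Lacoin \cite{Lacoin} on Brownian motion among Poissonian traps with heavy-tailed radii. The value $3/(3+\beta)$ appears in his lower bound on the wandering exponent. He obtains a matching upper bound for the point-to-plane problem on one line of parameters, where very large traps dominate. Dembin, Elboim and Peled \cite{DEP} found the exact exponents of directed surfaces in fractional Brownian disorder, using an exact shear identity. For curves, their wandering exponent is our $\xi$ when their Hurst parameter equals $(1-m\beta)/2$. Wandering exponents for weights that are constant along lattice lines are found in \cite{Marivain}.

We know of no earlier limit law, and no earlier matching exponents, for point-to-point distances in a bounded, uniformly positive, stationary and isotropic medium in dimension $d\ge2$. Our proofs use isotropy and the representation \eqref{g} in an essential way. We obtain no limit law when there is no effective rank below $1/\beta$.

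\subsection{Plan of the paper}

Section 2 collects estimates on functionals of $g$, and Section 3 proves the theorems. The core is the proof of Theorem \ref{red}, which improves the error exponent step by step. A bound on the error confines geodesics to a tube. In this tube the error hardly depends on the endpoints, which makes $T$ almost additive along lines. An almost additive functional is in turn close to the line integral of a polynomial in $g$, and this gives a better bound. The idea of improving exponents through additivity is familiar from elliptic homogenization \cite{AKM}.

\section{Preliminary results}

We write $B_r$ for the closed ball of radius $r$ around $0$, $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\HH=L^2(\R^d\times(0,\infty))$. Unless stated otherwise $p\ge2$, and constants may depend on $p$, on orders of derivatives and chaoses, and on the data 1--3. Recall that $H_k(g(x))=I_k(q_x^{\otimes k})$. We use three standard facts.
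\begin{itemize}
\item \emph{Hypercontractivity} \cite{NP}. One has $\|I_k(f)\|_p\le(p-1)^{k/2}\|I_k(f)\|_2$. Hence all $L^p$ norms, $1\le p<\infty$, are equivalent on a finite sum of chaoses.
\item \emph{Concentration} \cite{Bogachev}. If $|F(g+h)-F(g)|\le A\|v\|_\HH$ whenever $h(x)=\langle v,q_x\rangle$, then $\|F-\E F\|_p\le CA$.
\item \emph{Resampling}. Let $F$ be a function of independent variables $X_0,\dots,X_n$, and let $F^{(j)}$ be obtained by replacing $X_j$ with an independent copy. Then
\begin{equation}\label{ES}
\big\|F-\E[F|X_0]\big\|_p^2\le C\sum_{j=1}^n\|F-F^{(j)}\|_p^2 .
\end{equation}
This follows from Burkholder's inequality, since the martingale increments are conditional expectations of $F-F^{(j)}$.
\end{itemize}

\subsection{Covariance and shifts of the field}\label{sCM}

Let $\F_r$ be generated by $W$ on $\R^d\times(r,\infty)$. Split \eqref{g} accordingly as $g=g_{\le r}+g_{>r}$. The two fields are independent and invariant in law under rigid motions. The value $g_{\le r}(x)$ only involves the noise within distance $r$ of $x$, and $g_{>r}$ is smooth. From \eqref{g}, \eqref{R} and (3b), for $j\ge0$ and $r\ge1$,
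\begin{equation}\label{cov}
|\nabla^jR(x)|\le C|x|^{-\beta-j},\qquad 1-R(x)\le C|x|^{\min(\beta',1)},\qquad\|\nabla^jg_{>r}(x)\|_p\le Cr^{-\beta/2-j}.
\end{equation}
In particular $g$ is locally H\"older continuous, and its local H\"older norms have all moments.

\begin{lemma}\label{CM}
There is an integer $n$ with the following property. For $1\le r\le\rho$ and $h$ smooth, there is $h^\sharp\in\HH$, linear in $h$ and supported in $\R^d\times(0,r]$, such that $\langle h^\sharp,q_x\rangle=h(x)$ on $B_\rho$ and
\[
\|h^\sharp\|_\HH^2\le Cr^{\beta-d}\sum_{j=0}^nr^{2j}\int_{B_{2\rho}}|\nabla^jh|^2 .
\]
\end{lemma}

\begin{proof}
Let $u$ be the product of $h$ with a cut-off that equals $1$ on $B_\rho$, vanishes outside $B_{2\rho}$, and has $j$th derivatives of order $\rho^{-j}$. Put
\[
f(\omega)=\int_0^rs^{d-1}\sigma(s)^2\hat\varphi(s\omega)^2\,ds .
\]
For $s\le r$, let $h^\sharp(\cdot,s)$ have Fourier transform $s^{(d-1)/2}\sigma(s)\hat\varphi(s\omega)\hat u(\omega)/f(\omega)$. Then $\langle h^\sharp,q_x\rangle=u(x)$ and $\|h^\sharp\|^2_\HH=(2\pi)^{-d}\int|\hat u|^2/f$. We have $\hat\varphi(0)>0$, and $\sigma(s)^2\ge cr^{-\beta}(s/r)^{\beta'}$ for $s\le r$. Keeping only $s\le cr/(1+r|\omega|)$ in the definition of $f$ gives $f(\omega)\ge cr^{d-\beta}(1+r|\omega|)^{-d-\beta'}$. So any $n\ge(d+\beta')/2$ will do.
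\end{proof}

We call $F=F(g)$ \emph{$\rho$-local} if it is a Borel function of the restriction of $g$ to $B_\rho$. Let $\rho\ge1$, and let $F=\sum_kI_k(f_k)$ be $\rho$-local and square integrable. Lemma \ref{CM} with $h=1$ and $r=\rho$ gives $\|1^\sharp\|_\HH\le C\rho^{\beta/2}$. By the Cameron--Martin formula, $\E F(g+t)=\sum_kt^k\langle f_k,(1^\sharp)^{\otimes k}\rangle$. Therefore
\begin{equation}\label{Vk}
\V_k(F):=\frac{d^k}{dt^k}\Big|_{t=0}\E F(g+t)=k!\,\langle f_k,(1^\sharp)^{\otimes k}\rangle,\qquad|\V_k(F)|\le C\rho^{k\beta/2}\|F\|_2 .
\end{equation}

\subsection{Line integrals of Hermite polynomials}

Put $J_k(x,y)=\int_{[x,y]}H_k(g)$, so that $J_0(x,y)=|x-y|$. Since $\E H_j(g(0)+t)=t^j$,
\begin{equation}\label{VJ}
\V_k\big(J_j(x,y)\big)=k!\,|x-y|\,\mathbf 1_{\{j=k\}} .
\end{equation}
Let $\be'$ be the second coordinate vector. For $0<u\le\ell/2$, the points
\begin{equation}\label{rhombus}
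0,\qquad z_\pm=\sqrt{\ell^2-u^2}\,\be\pm u\be',\qquad z_*=z_++z_-
\end{equation}
are the vertices of a rhombus of side $\ell$.

\begin{lemma}\label{line}
Let $1\le k<1/\beta$.
\begin{itemize}
\item[(i)] $\|J_k(x,y)\|_p\le C|x-y|^{1-k\beta/2}$.
\item[(ii)] If $0<w\le r$, $|x-y|\le r$ and $|x-x'|,|y-y'|\le w$, then
\[
\|J_k(x,y)-J_k(x',y')\|_p\le Cr^{1/2}w^{(1-k\beta)/2}.
\]
\item[(iii)] If $1\le w\le r\le L$ and $\eta>0$, the supremum of $|J_k(x,y)-J_k(x',y')|$ over all such points in $B_L$ has $L^p$ norm at most $C_\eta L^\eta r^{1/2}w^{(1-k\beta)/2}$.
\item[(iv)] If $C\le u\le\ell/2$, then
\[
\|J_k(0,z_+)+J_k(z_+,z_*)-J_k(0,z_-)-J_k(z_-,z_*)\|_2\ge c\,\ell^{1/2}u^{(1-k\beta)/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The covariance of $H_k(g)$ is $K=k!R^k$, and $|\nabla^jK(x)|\le C|x|^{-k\beta-j}$ by \eqref{cov}. By hypercontractivity we may take $p=2$ in (i) and (ii). Then (i) is immediate.

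(ii) Let $\ell=|x-y|$. If $\ell\le8w$, use (i). Otherwise, parametrize the two segments affinely by $z(t)$ and $z'(t)$, $t\in[0,1]$, so that $|z(t)-z'(t)|\le w$. In $J_k(x',y')=|x'-y'|\int_0^1H_k(g(z'(t)))\,dt$, replacing $|x'-y'|$ by $\ell$ costs at most $Cw\ell^{-k\beta/2}\le Cw^{1-k\beta/2}$. The remaining difference has variance $\ell^2\iint\Delta(s,t)\,ds\,dt$, where
\[
\Delta(s,t)=K(z(s)-z(t))-K(z(s)-z'(t))-K(z'(s)-z(t))+K(z'(s)-z'(t)).
\]
If $\ell|s-t|\ge4w$, this second difference is at most $Cw^2(\ell|s-t|)^{-k\beta-2}$ in absolute value. On $\ell|s-t|<4w$, we bound each term separately: the integral of $K$ over a segment of length $Cw$ is at most $Cw^{1-k\beta}$. Both regions contribute at most $C\ell w^{1-k\beta}$.

(iii) By (ii) and Kolmogorov's theorem, there is $A$, independent of $p$, such that the oscillation of $J_k$ on $B_L\times B_L$ at distance $L^{-A}$ is bounded in $L^p$. It remains to take a maximum over a net with at most $CL^{C(A)}$ points. This costs a factor $CL^{C(A)/p}$, and we may take $p$ large.

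(iv) Let $R_s$ be the covariance of the part of $g$ coming from the scales $(s,2s]$, where $s\ge1$. By Schur's product theorem, $R^k-R_s^k$ is positive semidefinite, so we may replace $R$ by $R_s$ in the variance. Now $0\le R_s\le Cs^{-\beta}\mathbf 1_{B_{4s}}$, and $R_s\ge cs^{-\beta}$ on $B_{cs}$. Pairs of points on the same half of the rhombus contribute at least $c\ell s^{1-k\beta}$. Only a length $Cs\ell/u$ of the upper half lies within distance $4s$ of the lower half. So the other pairs subtract at most $C(s/u)\ell s^{1-k\beta}$. Take for $s$ a small multiple of $u$.
\end{proof}

\subsection{Local functionals}

For a rigid motion $\RR$ we write $F^\RR=F(g\circ\RR)$. The next lemma shows that the large-scale part of a local functional is insensitive to small motions.

\begin{lemma}\label{motion}
Let $1\le r\le\rho$, let $F$ be $\rho$-local, and assume that $|\RR x-x|\le w$ on $B_{2\rho}$. Then
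\[
\big\|\E[F^\RR-F\,|\,\F_r]\big\|_p\le C\Big(\frac\rho r\Big)^{d/2}\frac wr\,\|F\|_{2p}.
\]
\end{lemma}

\begin{proof}
Let $h=g_{>r}\circ\RR-g_{>r}$. The linear part of $\RR$ is within $w/\rho$ of the identity. So \eqref{cov} gives $\|\nabla^jh(x)\|_{2p}\le C(w/r)r^{-\beta/2-j}$ on $B_{2\rho}$. By Lemma \ref{CM}, $X=\|h^\sharp\|_\HH$ satisfies $\|X\|_{2p}\le C(\rho/r)^{d/2}w/r$.

Since $g_{\le r}\circ\RR$ has the law of $g_{\le r}$, we have $\E[F^\RR|\F_r]=\E[F(g+h)|\F_r]$. Given $\F_r$, the Cameron--Martin formula for $g_{\le r}$ and the Cauchy--Schwarz inequality yield
\[
\big|\E[F^\RR-F|\F_r]\big|\le(e^{X^2}-1)^{1/2}\,\E[F^2|\F_r]^{1/2}.
\]
On $\{X\le1\}$ the first factor is at most $2X$. On $\{X>1\}$ we use instead the bound $X\,\E[|F^\RR|+|F|\,|\,\F_r]$. H\"older's inequality concludes the proof.
\end{proof}

The second lemma is a quantitative form of Taqqu's reduction principle, for functionals that depend on a whole ball.

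\begin{lemma}\label{sums}
Fix $A\ge1$. Let $\rho\ge1$, let $F$ be $A\rho$-local, and let $F_i=F(g(\cdot+i\rho\be))$. Then, for every integer $N\ge1$,
\begin{equation}\label{sum1}
\bigg\|\sum_{i=0}^{N-1}F_i-\sum_{0\le k<1/\beta}\frac{\V_k(F)}{k!\,\rho}J_k(0,N\rho\be)\bigg\|_p\le C_A\sqrt N\log(2N)\,\|F\|_p .
\end{equation}
In particular,
\begin{equation}\label{sum2}
\Big\|\sum_{i=0}^{N-1}(F_i-\E F)\Big\|_p\le C_AN^{1-\beta/2}\|F\|_p .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Vk} and Lemma \ref{line}(i), \eqref{sum1} implies \eqref{sum2}. For the same reason, subtracting $\sum_{k<1/\beta}\V_k(F)J_k(0,\rho\be)/(k!\rho)$ from $F$ multiplies $\|F\|_p$ by at most a constant. By \eqref{VJ}, we may thus assume that $\V_k(F)=0$ for all $0\le k<1/\beta$. We claim that
\begin{equation}\label{decay}
\|\E[F|\F_s]\|_p\le C(\rho/s)^{1/2}\|F\|_p,\qquad s\ge\rho .
\end{equation}

Let $\HH_0$ be the closed span of $\{q_x:x\in B_{A\rho}\}$, and write $F=\sum_kI_k(f_k)$ with $f_k\in\HH_0^{\otimes k}$. Let $\Pi:\HH_0\to\HH$ be the multiplication by $\mathbf 1_{\{r>s\}}$. Then $\E[F|\F_s]=\sum_kI_k(\Pi^{\otimes k}f_k)$. We use Lemma \ref{CM} with both radii equal to $A\rho$, and compare $\Pi$ with the rank one operator $\Pi_0v=\langle v,1^\sharp\rangle\,\Pi q_0$. Let $h=g_{>s}-g_{>s}(0)$. For $v=\sum_ja_jq_{x_j}\in\HH_0$,
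\[
I_1(\Pi v-\Pi_0v)=\sum_ja_jh(x_j)=\langle v,h^\sharp\rangle .
\]
By \eqref{cov} and Lemma \ref{CM}, it follows that
\[
\|\Pi-\Pi_0\|\le C(\rho/s)^{1+\beta/2},\qquad\|\Pi_0\|+\|\Pi\|\le C(\rho/s)^{\beta/2}.
\]
For $k<1/\beta$ we have $\Pi_0^{\otimes k}f_k=0$ by \eqref{Vk}, so $\|\Pi^{\otimes k}f_k\|\le C(\rho/s)\|f_k\|$. By hypercontractivity,
\[
\|\E[F|\F_s]\|_p\le\Big(C\frac\rho s+\sum_{k\ge1/\beta}\big(C(\rho/s)^{\beta/2}\big)^k\Big)\|F\|_2 .
\]
This proves \eqref{decay} when $\rho/s$ is small enough, and \eqref{decay} is trivial otherwise.

Now let $N\le2^n<2N$. Put $F_{i,-1}=F_i$ and $F_{i,j}=\E[F_i|\F_{2^j\rho}]$ for $0\le j\le n$. Given $\F_{2^j\rho}$, the variables $F_{i,j-1}-F_{i,j}$ are centred and $C2^j$-dependent in $i$. By \eqref{decay}, their $L^p$ norms are at most $C2^{-j/2}\|F\|_p$. Split them into $C2^j$ conditionally independent families and apply \eqref{ES} to each. Their sum over $i$ then has norm at most
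\[
C2^j\,(N2^{-j})^{1/2}\,2^{-j/2}\|F\|_p=C\sqrt N\|F\|_p .
\]
The same bound holds for $\sum_iF_{i,n}$, by \eqref{decay} and the triangle inequality. Summing over $j$ gives \eqref{sum1}.
\end{proof}

\subsection{Some facts about geodesics}\label{sgeo}

After dividing $\Phi$ by a constant, we may and do assume that
\begin{equation}\label{norm}
\Phi=1+\delta\psi,\qquad0\le\psi\le1,\qquad\operatorname{Lip}(\psi)\le1,\qquad0<\delta\le\Lambda-1,
\end{equation}
for some fixed $\Lambda\ge2$. Then $T$ is a metric with $|x-y|\le T(x,y)\le(1+\delta)|x-y|$, so it is $\Lambda$-Lipschitz in each variable. Geodesics exist by the Arzel\`a--Ascoli theorem, and have length at most $(1+\delta)|x-y|$. In particular $T(0,x)$ is $\Lambda|x|$-local. Every piece of a geodesic is a geodesic, so a geodesic spends a length at most $2\Lambda s$ in any ball of radius $s$. Finally,
\begin{equation}\label{excess}
|z|+|z-x|-|x|\ge w^2/|x|\qquad\text{if }\operatorname{dist}(z,[0,x])=w\le|x| .
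\end{equation}
Indeed, the left side is at least $\sqrt{|x|^2+4w^2}-|x|$ if the point of $[0,x]$ nearest to $z$ is interior, and at least $w$ otherwise.

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{red}}

Fix $m$ and $\Lambda$, and let
\[
\theta_*=1-\zeta=\frac{4\alpha}{3+2\alpha}\in\Big(\frac\beta2,\frac12\Big].
\]
All constants below are uniform over the functions $\Phi$ that satisfy \eqref{norm} and the hypothesis of the theorem. At a scale $L\ge1$, we write $X=\OO(A)$ if
\[
\|X\|_p\le C_{p,\eta}\,\delta^{1-\eta}L^\eta A\qquad\text{for all }p<\infty\text{ and }\eta\in(0,1).
\]
The factor $\delta^{1-\eta}$ matters only for Theorem \ref{ranks}. By taking $p$ large, we see that the maximum of $C(L/\delta)^C$ variables that are uniformly $\OO(A)$ is again $\OO(A)$.

For $\theta\in[\beta/2,\theta_*]$, let $(\mathrm P_\theta)$ be the following statement. The limit $V_k$ exists for $k\beta<2\theta$, and
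\[
Y(x,y):=T(x,y)-\sum_{0\le k<2\theta/\beta}\frac{V_k}{k!}J_k(x,y)=\OO(L^{1-\theta})\qquad\text{for }|x-y|=L\ge1 .
\]
Here $V_0=\mu$. We must prove $(\mathrm P_{\theta_*})$, and we do so in six steps. Throughout, $x=L\be$.

\bigskip\noindent
{\bf (a) Proof of $(\mathrm P_{\beta/2})$.} Let $h(z)=\langle v,q_z\rangle$ with $v\in\HH$, and let $\gamma$ be a geodesic from $0$ to $x$ for $g$. Then
\[
T^{g+h}(0,x)-T^g(0,x)\le\delta\int_\gamma|h|\le\delta\|v\|_\HH\Big(\int_\gamma\int_\gamma R(z-z')\Big)^{1/2}\le C\delta\|v\|_\HH L^{1-\beta/2},
\]
by \eqref{cov} and the bound on the length of $\gamma$ in balls. The same holds with $g$ and $g+h$ exchanged. Let $\tau(L)=\E\,T(0,L\be)$. By concentration, $T(0,x)-\tau(L)=\OO(L^{1-\beta/2})$.

For the mean we use a standard doubling argument, see for instance \cite{HN}. A path from $0$ to $2x$ must leave the open balls of radius $L$ around $0$ and $2x$, which are disjoint. Using isotropy and a net of mesh $\delta$ on the sphere, we get
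\[
2\tau(L)\ge\tau(2L)\ge2\,\E\min_{|a|=L}T(0,a)=2\tau(L)+\OO(L^{1-\beta/2}).
\]
Summing over the scales $2^jL$ gives $\tau(L)/L-\mu=\OO(L^{-\beta/2})$. This proves $(\mathrm P_{\beta/2})$.

\bigskip\noindent
{\bf (b) Confinement of geodesics.} Assume $(\mathrm P_\theta)$ for some $\theta\le\theta_*$. Applying \eqref{Vk} and \eqref{VJ} to $Y(0,x)$ gives
\begin{equation}\label{Vrate}
V_k(L)-V_k\mathbf 1_{\{k\beta<2\theta\}}=\frac{\V_k(Y(0,x))}L=\OO(L^{k\beta/2-\theta}).
\end{equation}
For $k\ge1$ we have $|V_k(1)|=|\V_k(T(0,\be)-1)|\le C\delta$. Hence $V_k=\OO(1)$ for $1\le k<2\theta/\beta$. Since $V_k=0$ for $1\le k<m$, we can write
\[
T(a,b)=\mu|a-b|+J(a,b)+Y(a,b),\qquad J=\sum_{m\le k<2\theta/\beta}\frac{V_k}{k!}J_k .
\]
If $m\beta\ge1$, then $J=0$. For $1\le w\le r\le CL$, with all points ranging over $B_{CL}$, we have
\begin{align}
\sup\big\{|J(a,b)-J(a',b')|:\ |a-b|\le r,\ |a-a'|,|b-b'|\le w\big\}&=\OO(r^{1/2}w^{1/2-\alpha}),\label{supJ}\\
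\sup\big\{|Y(a,b)|:\ |a-b|\le r\big\}&=\OO(r^{1-\theta}).\label{supY}
\end{align}
The first bound is Lemma \ref{line}(iii). For the second, use $(\mathrm P_\theta)$ on a net of mesh $\min(\delta,1)$. Moving the endpoints to the net changes $T(a,b)-\mu|a-b|$ by at most $C\delta$, and changes $J$ by $\OO(r^{1/2})$ according to \eqref{supJ}. Pairs with $|a-b|\le1$ are covered by $|Y|\le\delta+|J|$ and \eqref{supJ}.

Fix $\eta_0\in(0,\theta/4)$ and set $w=L^{1-\theta/2+\eta_0}$. A direct computation gives
\begin{equation}\label{key}
L^{1/2}w^{1/2-\alpha}\le L^{1-\theta-\frac{3+2\alpha}4(\theta_*-\theta)+\eta_0/2}.
\end{equation}
Let $\mathcal E$ be the event that all geodesics from $0$ to $x$ stay within distance $w$ of $[0,x]$. If $\mathcal E$ fails, some geodesic contains a point $z$ at distance exactly $w$ from $[0,x]$. Let $z_0$ be the nearest point of the segment. From $T(0,z)+T(z,x)=T(0,x)$, \eqref{excess} and $\mu\ge1$, we get
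\[
\frac{w^2}L\le Y(0,x)-Y(0,z)-Y(z,x)+\big[J(0,z_0)-J(0,z)\big]+\big[J(z_0,x)-J(z,x)\big].
\]
The left side equals $L^{1-\theta+2\eta_0}$. By \eqref{supJ}--\eqref{key}, the right side is $\OO(L^{1-\theta+\eta_0/2})$, uniformly in $z$. Markov's inequality gives
\begin{equation}\label{tube}
\PP(\mathcal E^c)\le C_{K,\eta_0}L^{-K}\qquad\text{for every }K .
\end{equation}
In particular, $X\mathbf 1_{\mathcal E^c}=\OO(1)$ whenever $X=\OO(L)$.

\bigskip\noindent
{\bf (c) The small scales contribute little to $Y$.} From now on $\theta<\theta_*$. Set
\[
\kappa=\frac\theta{2d+4},\qquad\lambda=\kappa(\theta_*-\theta),\qquad r=L^{1-\kappa}.
\]
Note that $w\le r$. We claim that
\begin{equation}\label{small}
Y(0,x)-\E[Y(0,x)|\F_r]=\OO(L^{1-\theta-\lambda}).
\end{equation}

Let $W_j$ be the restriction of $W$ to $\{jr\le y_1<(j+1)r\}\times(0,r]$. Given $\F_r$, the variable $Y(0,x)$ depends on at most $CL/r$ of the $W_j$. Resample one of them, and use primes for the new quantities. The field changes only in the interior of the slab $\Sigma=\{(j-1)r\le y_1\le(j+2)r\}$.

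Suppose that $\mathcal E$ holds, and let $\gamma$ be a geodesic from $0$ to $x$ for $g$. If $\gamma$ misses $\Sigma$, then so does $[0,x]$, and $Y'(0,x)\le Y(0,x)$. Otherwise, let $a$ and $b$ be the first and the last point of $\gamma$ in $\Sigma$. Replacing the piece between them by a geodesic for $g'$ gives
\[
T'(0,x)-T(0,x)\le T'(a,b)-T(a,b).
\]
Let $a_0,b_0$ be the points of $[0,x]$ nearest to $a,b$. Then $|a-a_0|,|b-b_0|\le w$ and $|a-b|\le5r$. Either $a=0$, or $a$ lies on the face of $\Sigma$ nearest to $0$. Either $b=x$, or $b$ lies on the face nearest to $x$. It follows that $[0,x]\cap\Sigma\subset[a_0,b_0]$, and so
\[
J'(0,x)-J(0,x)=J'(a_0,b_0)-J(a_0,b_0).
\]
Subtracting this from the previous inequality, we obtain
\[
Y'(0,x)-Y(0,x)\le Y'(a,b)-Y(a,b)+\big[J'(a,b)-J'(a_0,b_0)\big]-\big[J(a,b)-J(a_0,b_0)\big].
\]
The bounds \eqref{supJ} and \eqref{supY} hold for both $g$ and $g'$. Exchanging their roles and using \eqref{tube}, we find
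\[
Y'(0,x)-Y(0,x)=\OO\big(r^{1-\theta}+r^{1/2}w^{1/2-\alpha}\big).
\]
By \eqref{ES}, the left side of \eqref{small} is
\[
\OO\big(L^{1-\theta-\kappa(1/2-\theta)}+L^{1/2}w^{1/2-\alpha}\big).
\]
Now \eqref{small} follows from $\theta_*\le1/2$ and \eqref{key}, since $\eta_0$ is arbitrary.

\bigskip\noindent
{\bf (d) $T$ is almost additive.} Let $|a|=L$ and $|a-x|\le Cw$. There is a rotation $\RR$ about $0$ that maps $x$ to $a$ and moves the points of $B_{2\Lambda L}$ by at most $C'w$. Since $Y(0,a)=Y(0,x)^\RR$, Lemma \ref{motion} gives
\[
\E[Y(0,a)-Y(0,x)|\F_r]=\OO\Big(L^{1-\theta}\Big(\frac Lr\Big)^{d/2}\frac wr\Big)=\OO(L^{1-\theta-\theta/4+\eta_0}).
\]
We have $\lambda\le\theta/4$, and by isotropy \eqref{small} also holds for $Y(0,a)$. The difference $J(0,a)-J(0,x)$ is controlled by \eqref{supJ} and \eqref{key}. Using once more a net of mesh $\delta$, we conclude that
\begin{equation}\label{cap}
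\sup\big\{|T(0,a)-T(0,x)|:\ |a|=L,\ |a-x|\le Cw\big\}=\OO(L^{1-\theta-\lambda+\eta_0}).
\end{equation}

Let now $z\in[0,x]$ with $|z|,|x-z|\ge\max(1,L/3)$. On a geodesic from $0$ to $x$, let $a$ be the first point with $|a|=|z|$, and $b$ the last point with $|b-x|=|z-x|$. Since $|a-x|\ge|z-x|$, the point $a$ does not come after $b$. Thus $T(0,x)\ge T(0,a)+T(b,x)$. On $\mathcal E$, both $a$ and $b$ lie within $2w$ of $z$. We apply \eqref{cap} around $0$ at scale $|z|$, and around $x$ at scale $|x-z|$. Together with \eqref{tube}, and since $\eta_0$ is arbitrary, this gives
\begin{equation}\label{add}
0\le T(0,z)+T(z,x)-T(0,x)=\OO(L^{1-\theta-\lambda}).
\end{equation}

\bigskip\noindent
{\bf (e) Convergence of the coefficients.} Applying $\V_k$ to \eqref{add}, we obtain
\[
V_k(jL)-V_k(L)=\OO(L^{k\beta/2-\theta-\lambda}),\qquad j=2,3 .
\]
Let $k\beta<2\theta+\lambda$, so that this exponent is less than $-\lambda/2$. Then $v(L)=\lim_nV_k(2^nL)$ exists, uniformly in $L\ge1$, and $v(2L)=v(3L)=v(L)$. The function $V_k(\cdot)$ is continuous, by \eqref{Vk} and the Lipschitz property of $T$. Hence $v$ is continuous. The numbers $2^i3^j$, $i,j\in\mathbb Z$, are dense in $(0,\infty)$, so $v$ is constant. We have shown that $V_k$ exists and that
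\begin{equation}\label{Vbetter}
V_k(L)-V_k=\OO(L^{k\beta/2-\theta-\lambda})\qquad(k\beta<2\theta+\lambda).
\end{equation}
As in (b), it follows that $V_k=\OO(1)$ for these $k\ge1$.

\bigskip\noindent
{\bf (f) Improvement of the exponent and conclusion.} Let $N$ be the largest power of $2$ with $N\le L^{\lambda/2}$, and let $\rho=L/N$. The function $T-Y$ is exactly additive along a segment. Splitting $[0,x]$ dyadically and using \eqref{add}, we get
\[
Y(0,x)=\sum_{i=0}^{N-1}Y\big(i\rho\be,(i+1)\rho\be\big)+\OO(N\rho^{1-\theta-\lambda}).
\]
Apply Lemma \ref{sums} to $F=Y(0,\rho\be)$. The values $\V_k(F)$ are given by the equality in \eqref{Vrate}, so that
\[
T(0,x)=\sum_{0\le k<1/\beta}\frac{V_k(\rho)}{k!}J_k(0,x)+\OO\big(N\rho^{1-\theta-\lambda}+\sqrt N\rho^{1-\theta}\big).
\]
We estimate the terms of the sum with Lemma \ref{line}(i). If $k\beta<2\theta+\lambda$, then by \eqref{Vbetter} replacing $V_k(\rho)$ with $V_k$ costs
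\[
\OO(\rho^{k\beta/2-\theta-\lambda}L^{1-k\beta/2})=\OO(N\rho^{1-\theta-\lambda}).
\]
If $k\beta\ge2\theta+\lambda$, then by \eqref{Vrate} the whole term is
\[
\OO(\rho^{k\beta/2-\theta}L^{1-k\beta/2})=\OO(L^{1-\theta}N^{-\lambda/2}).
\]
Moreover $N\rho^{1-\theta-\lambda}\le L^{1-\theta-\lambda/2}$ and $\sqrt N\rho^{1-\theta}\le L^{1-\theta}N^{-\lambda}$. So all the errors are $\OO(L^{1-\theta'})$, where $\theta'=\theta+\lambda^2/4$. The terms $V_kJ_k(0,x)$ with $2\theta'\le k\beta<2\theta+\lambda$ are $\OO(L^{1-\theta'})$ too. Hence $(\mathrm P_{\theta'})$ holds.

The increment $\theta'-\theta$ is continuous in $\theta$ and lies in $(0,\theta_*-\theta)$. Starting from (a), we therefore obtain $(\mathrm P_\theta)$ along a sequence $\theta\uparrow\theta_*$. For $\theta$ close to $\theta_*$, the set $\{k:k\beta<2\theta\}$ is the same as for $\theta_*$. Since $\OO$ allows a factor $L^\eta$, $(\mathrm P_{\theta_*})$ follows. \qed

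\subsection{Proof of Theorem \ref{main}}

We keep the notation $J$ and $Y$, now with $\theta=\theta_*$ and $\alpha=m\beta/2$. Step (b) above applies to this value of $\theta$. Constants may depend on $\Phi$. We shall use the relations
\[
\tfrac12<\zeta<H,\qquad1-\tfrac{\theta_*}2=\xi,\qquad\tfrac12+\xi\big(\tfrac12-\alpha\big)=2\xi-1=\zeta .
\]

\bigskip\noindent
{\bf (a) The limit law.} By \eqref{supY} and Lemma \ref{line}(iii), the suprema over $B_{CL}\times B_{CL}$ of $|Y|$ and of $|J_k|$, $m<k<1/\beta$, are $o(L^H)$ in every $L^p$. It remains to consider $L^{-H}J_m(Lx,Ly)$. By the scaling of white noise, this field has the law of
\[
I_m\Big(\int_{[x,y]}(q_z^L)^{\otimes m}\,dz\Big),
\]
where $q^L$ is the kernel in \eqref{g} with $\sigma(r)$ replaced by $L^{\beta/2}\sigma(Lr)$. By (3b) and (3c), $0\le q^L\le Cq^\infty$ and $q^L\to q^\infty$ pointwise. The kernel in \eqref{Z} has squared norm $c_1^m\iint_{[x,y]^2}|z-z'|^{-m\beta}<\infty$. Dominated convergence gives convergence to $Z(x,y)$ in $L^2$, hence in every $L^p$. The bound of Lemma \ref{line}(ii) is invariant under this scaling, and gives tightness by Kolmogorov's criterion. The variance follows from $\E Z(0,\be)^2=m!\,c_1^m/(H(2H-1))$.

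Finally, $(g(n\be))_{n}$ is a stationary standard Gaussian sequence with covariance equivalent to $c_1n^{-\beta}$. By \cite{DM,Taqqu}, $L^{-H}\sum_{n\le Lt}H_m(g(n\be))$ converges in finite-dimensional distributions to a multiple of the Hermite process. This sum and $J_m(0,Lt\be)$ have variances and a covariance with the same leading term, so their difference is $o(L^H)$ in $L^2$. This identifies $Z(0,t\be)$ and proves (i).

\bigskip\noindent
{\bf (b) The upper bounds.} The upper bound in (ii) is \eqref{tube}. The one in (iii) follows from $\E\,T(0,L\be)-\mu L=\E\,Y(0,L\be)=\OO(L^\zeta)$.

\bigskip\noindent
{\bf (c) The cost of staying in a thin tube.} We compare a tube with displaced copies of itself, in the spirit of \cite{LNP}. Fix $0<\nu\le(1-\xi)/(2d+4)$. Let $\rho$ be large, let $N\in[\rho^\nu,\rho^{2\nu}]$ be an integer, and put $\ell=N\rho$. In this step, $\OO$ refers to the scale $\rho$. Let $D_i$ be the $(d-1)$-dimensional disc of radius $\rho^\xi$, centred at $i\rho\be$ and orthogonal to $\be$. For $a\in D_i$ and $b\in D_{i+1}$, set
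\[
X_i(a,b)=T(a,b)-\mu\rho-J\big(i\rho\be,(i+1)\rho\be\big).
\]
Since $0\le|a-b|-\rho\le2\rho^\zeta$, \eqref{supJ} and \eqref{supY} give $\sup|X_i|=\OO(\rho^\zeta)$. Define
\[
S=\min\Big\{\sum_{i=0}^{N-1}X_i(a_i,a_{i+1}):\ a_i\in D_i\Big\}.
\]
We claim that, for large $\rho$,
\begin{equation}\label{cost}
\E S\ge c\,\ell^\zeta .
\end{equation}

The variable $S$ is $C\ell$-local, and $S=\OO(N\rho^\zeta)$. Replacing $a_0$ by $0$ and $a_N$ by $\ell\be$ in a minimizing chain changes only two terms. Therefore
\begin{equation}\label{chain}
T(0,\ell\be)\le\mu\ell+J(0,\ell\be)+S+\OO(\rho^\zeta).
\end{equation}
Each function $X_i$ depends only on $g$ within distance $C\rho$ of $i\rho\be$. Resampling the noise of scales at most $\rho$ in a slab of width $\rho$ thus changes a bounded number of them. By \eqref{ES}, $S-\E[S|\F_\rho]=\OO(\sqrt N\rho^\zeta)$. Let $\RR$ be a rigid motion that moves the points of $B_{2C\ell}$ by at most $C'\ell^\xi$. Lemma \ref{motion} then gives
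\begin{equation}\label{stable}
S^\RR-S=\OO\big(\sqrt N\rho^\zeta+N\rho^\zeta N^{d/2}\ell^\xi/\rho\big)=\OO(\sqrt N\rho^\zeta),
\end{equation}
by the choice of $\nu$.

Consider the rhombus \eqref{rhombus} with $u=s\ell^\xi$, where $s\in(0,1)$ is to be chosen. Let $J_\pm=J(0,z_\pm)+J(z_\pm,z_*)$, and let $S^{(j)}$ be the translate of $S$ by $j\ell\be$. Each side of the rhombus is the image of $[0,\ell\be]$ or of $[\ell\be,2\ell\be]$ under a motion to which \eqref{stable}, or its translate, applies. Using \eqref{chain} on the four sides, we obtain
\[
T(0,z_*)\le2\mu\ell+\min(J_+,J_-)+S^{(0)}+S^{(1)}+\OO(\sqrt N\rho^\zeta).
\]
Now take expectations. By subadditivity, $\E\,T(0,z_*)\ge\mu|z_*|\ge2\mu\ell-2\mu u^2/\ell$. Since $V_m\ne0$, Lemma \ref{line}(iv), the orthogonality of chaoses and hypercontractivity give
\[
\E\min(J_+,J_-)=-\tfrac12\E|J_+-J_-|\le-c\,\ell^{1/2}u^{1/2-\alpha}.
\]
Hence
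\[
2\,\E S\ge\big(cs^{1/2-\alpha}-2\mu s^2\big)\ell^\zeta-\OO(N^{1/2-\zeta}\ell^\zeta).
\]
Choose $s$ so that the bracket is positive. Since $\zeta>1/2$ and $N\ge\rho^\nu$, the last term is $o(\ell^\zeta)$. This proves \eqref{cost}.

\bigskip\noindent
{\bf (d) The lower bounds.} The choice $a_i=i\rho\be$ shows that $\E S\le N(\E\,T(0,\rho\be)-\mu\rho)$. By \eqref{cost},
\[
\E\,T(0,\rho\be)-\mu\rho\ge c\rho^\zeta/N\ge c\rho^{\zeta-2\nu}.
\]
As $\nu$ is arbitrarily small, (iii) follows.

For (ii), let $N=\lceil L^\nu\rceil$, $M=\lceil L^{4\nu/\beta}\rceil$ and $\rho=L/(MN)$. If $\nu$ is small and $L$ is large, then $N\in[\rho^\nu,\rho^{2\nu}]$ and $\rho^\xi\ge L^{\xi-\eta}$. Suppose that some geodesic from $0$ to $L\be$ stays within distance $\rho^\xi$ of the segment. Its first hitting points $a_i$ of the hyperplanes $\{y_1=i\rho\}$, $0\le i\le MN$, are visited in order, and $a_i\in D_i$. Thus $T(0,L\be)\ge\sum_iT(a_i,a_{i+1})$, and therefore $Y(0,L\be)\ge\sum_{j<M}S^{(j)}$. By \eqref{cost}, this implies
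\[
cM\ell^\zeta\le|Y(0,L\be)|+\Big|\sum_{j<M}(S^{(j)}-\E S)\Big| .
\]
The first term on the right is $\OO(M^\zeta\ell^\zeta)$. The second is $\OO(M^{1-\beta/2}N\rho^\zeta)$, by \eqref{sum2}. Both bounds are smaller than $M\ell^\zeta$ by a positive power of $L$. By Markov's inequality, the event has probability at most $C_KL^{-K}$ for every $K$. \qed

\subsection{Proof of Theorem \ref{corr}}

Write $\e T(y/\e,x/\e)=\mu|x-y|+\e^{m\beta/2}F_\e(y,x)$, and let $F=V_mZ/m!$. By Theorem \ref{main}(i) and Skorokhod's representation theorem, along any sequence $\e\to0$ we may assume that $F_\e\to F$ uniformly on $\overline U\times\overline U$, almost surely.

Let $x_\e\to x$. Let $y_\e$ be a minimizer in the formula for $u^\e(x_\e)$, and let $\bar y_\e\in\Gamma(x_\e)$. Then
\[
F_\e(y_\e,x_\e)\le\frac{u^\e(x_\e)-\bar u(x_\e)}{\e^{m\beta/2}}\le F_\e(\bar y_\e,x_\e),
\]
and all cluster points of $y_\e$ and $\bar y_\e$ belong to $\Gamma(x)$. If $x_\e=x$, take for $\bar y_\e$ a minimizer of $F(\cdot,x)$ on $\Gamma(x)$. The middle term then converges to $\min_{\Gamma(x)}F(\cdot,x)$, which proves the first assertion. If $\Gamma(x)=\{y\}$, it converges to $F(y,x)$ for every sequence $x_\e\to x$. This gives uniform convergence on $A$. \qed

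\subsection{Proof of Theorem \ref{ranks}}

{\bf (a) Increasing profiles.} We use a greedy lattice animal bound as in \cite{CGGK}, at each scale. Write $g=\sum_{j\ge0}g_j$, where $g_0=g_{\le1}$ and $g_j$ comes from the scales $(2^{j-1},2^j]$. Tile $\R^d$ by cubes $Q$ of side $s=2^j$. The variables $s^{\beta/2}\sup_Q|g_j|$ form a finite-range dependent family, and their range and exponential moments are bounded uniformly in $j$.

A path from $0$ of length at most $\Lambda L$ is covered by a connected set of $n\le C(1+L/s)$ cubes containing $0$, and there are at most $C^n$ such sets. By Jensen's and H\"older's inequalities, the maximum over these sets of the sum of the above variables has mean at most $Cn$. A geodesic from $0$ to $L\be$, for any shift of $g$, spends a length at most $C\min(s,L)$ in each cube. Summing over $j$, we find a random variable $\Xi$ that bounds $\int_\gamma|g|$ for all such geodesics, with
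\[
\E\,\Xi\le CL\sum_j2^{-j\beta/2}\le C'L .
\]
Let $K=2C'$ and $0<t\le1$, and let $\gamma$ be a geodesic for $g+t$. Then
\[
T^{g+t}(0,L\be)-T^g(0,L\be)\ge\int_\gamma\big(\Phi(g+t)-\Phi(g)\big)\ge t\,\Big(L-\frac\Xi K\Big)\min_{[-K,K+1]}\Phi' .
\]
Hence $V_1(L)\ge\frac12\min_{[-K,K+1]}\Phi'>0$ for all $L\ge1$. This proves (i).

\bigskip\noindent
{\bf (b) Small contrast.} Take $\Lambda=2$ in \eqref{norm}, and write $\hat\psi_k=\E[\psi(g(0))H_k(g(0))]$. For $1\le k<1/\beta$, let $\mathcal G_k$ be the class of those $\Phi$ for which $V_1=\dots=V_{k-1}=0$. By \eqref{Vrate} with $m=k$ and $\theta=\theta_*$, there is $\lambda_k>0$ such that
\begin{equation}\label{unif}
|V_k(L)-V_k|\le C_\eta\,\delta^{1-\eta}L^{-\lambda_k}\qquad\text{on }\mathcal G_k,\text{ for all }\eta\in(0,1).
\end{equation}

Let $\gamma$ be a geodesic from $0$ to $L\be$, parametrized by arc length. For $s\le L$, we have $|\gamma(s)|\le s$ and $\gamma(s)\cdot\be\ge s-\delta L$. Hence $|\gamma(s)-s\be|\le\sqrt{2\delta}\,L$. Since
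\[
L+\delta\int_0^L\psi\big(g(\gamma(s))\big)\,ds\le T(0,L\be)\le L+\delta\int_0^L\psi\big(g(s\be)\big)\,ds,
\]
the H\"older continuity of $g$ and \eqref{Vk} provide $a,A>0$ such that
\[
|V_k(L)-\delta\hat\psi_k|\le C\delta^{1+a}L^A .
\]
Take $L=\delta^{-a/(2A)}$, and $\eta$ small in \eqref{unif}. We obtain
\begin{equation}\label{contrast}
V_k/\delta-\hat\psi_k\to0\qquad\text{as }\delta\to0,\text{ uniformly on }\mathcal G_k .
\end{equation}
If $\Phi$ is even, then $V_1(L)=0$, because $-g$ has the law of $g$. Up to a constant factor, $1+\delta\cos$ has the form \eqref{norm} with $\psi=(1+\cos)/2$, and $\hat\psi_2=-e^{-1/2}/2\ne0$. So \eqref{contrast} proves the last assertion of (ii).

\bigskip\noindent
{\bf (c) Arbitrary rank.} Let $2\le m<1/\beta$. Smooth compactly supported functions are dense in Gaussian $L^2$. We can therefore find such functions $\psi_1,\dots,\psi_m$, and $a_0>0$, with
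\[
\E[\psi_j(g(0))H_k(g(0))]=a_0\mathbf 1_{\{j=k\}},\qquad1\le j,k\le m .
\]
After scaling them down, the functions
\[
\Phi_u=1+\delta\Big(\frac12+\psi_m+\sum_{j<m}u_j\psi_j\Big),\qquad u\in[-1,1]^{m-1},
\]
all satisfy \eqref{norm}. Let $K_k=\{u:\Phi_u\in\mathcal G_k\}$, so that $K_1$ is the whole cube. By \eqref{Vk}, $V_k(L)$ is continuous in $u$. By \eqref{unif}, $V_k$ is continuous on $K_k$. Since $K_{k+1}=K_k\cap\{V_k=0\}$, all the sets $K_k$ are closed.

Choose $\delta$ so small that, by \eqref{contrast}, $V_m\ne0$ on $K_m$ and
\[
f_k(u):=u_k-\frac{V_k}{a_0\delta}\in[-1,1]\qquad\text{on }K_k,\quad1\le k<m .
\]
By Tietze's theorem, each $f_k$ extends to a continuous map from the cube to $[-1,1]$. By Brouwer's theorem, $(f_1,\dots,f_{m-1})$ has a fixed point $u$. If $u\in K_k$ with $k<m$, then $f_k(u)=u_k$ means that $V_k=0$, that is, $u\in K_{k+1}$. By induction $u\in K_m$, and $\Phi_u$ has effective Hermite rank $m$. \qed

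\end{document}
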